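\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{definition}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\db}{\bar\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Parameter Dependence of Weighted Bergman Kernels on Lipschitz Domains}
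\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\delta$ be the boundary distance of a bounded pseudoconvex domain in
$\mathbb C^n$. We prove that the Bergman kernel of $\delta^t\,dV$ is real
analytic in $t$ on the whole interval $(-1,\infty)$ as soon as the boundary
is Lipschitz. This was known for $C^2$ boundaries. Neither hypothesis can be
removed. For every modulus of continuity weaker than Lipschitz there is a
pseudoconvex domain on which analyticity fails on every parameter interval,
and without pseudoconvexity it can fail for a $C^\infty$ boundary. The
positive result extends to a Banach space of unbounded perturbations of the
weight, which gives derivative formulas and Gevrey estimates for general
boundary-degenerate densities. The main step extends Kohn's theorem on the
solvability of $\bar\partial$ in $W^s(\Omega)$ and in
$C^\infty(\overline\Omega)$ to Lipschitz pseudoconvex domains, and answers a
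question posed by Shaw.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb C^n$ be a bounded domain and let $\varphi$ be a
real, locally bounded Borel function on $\Omega$. Put
\[
L^2(\Omega,\varphi):=L^2(\Omega,e^{-\varphi}dV),\qquad
A^2(\Omega,\varphi):=L^2(\Omega,\varphi)\cap\mathcal O(\Omega),
\]
and let $K_\varphi$ and $P_\varphi$ be the associated Bergman kernel and
projection. Let $\delta$ be the Euclidean distance to $\partial\Omega$. For
$\varphi=-t\log\delta$ we use the shorter notation $L^2_t$, $A^2_t$, $K_t$
and $\|\cdot\|_t$. Only the range $t>-1$ is of interest, because
$A^2_t=\{0\}$ for $t\le-1$ \cite{Chen14}.

Pasternak-Winiarski \cite{PW90} showed that $K_\varphi$ is analytic under
bounded perturbations of $\varphi$, but a change of the exponent $t$ is an
unbounded perturbation. For powers of a smooth defining function of a
strictly pseudoconvex domain, Engli\v{s} \cite{Englis10} continued the
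kernel meromorphically in the exponent. Recently Marinescu and Xing
\cite[Theorem~1.3]{MX26} proved that $K_t$ is real analytic on
$(-1,\infty)$ whenever $\Omega$ is pseudoconvex with $C^2$ boundary. Their
proof rests on Chen's estimate for $\db$ in $L^2_t$ \cite{Chen14}, which for
$t<0$ uses local Diederich--Forn\ae ss exponents close to one. A Lipschitz
pseudoconvex domain has a positive exponent \cite{Harrington08}, but it need
not be close to one, so this route does not reach all $t>-1$.

Our main result gives the full range on Lipschitz domains.

\begin{theorem}\label{th:main}
Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain with
Lipschitz boundary, and let $J\subset(-1,\infty)$ be a compact interval.
There is $R_J>0$ such that
\begin{equation}\label{eq:main}
\sup_{t\in J}\|\partial_t^mK_t\|_{C^\ell(S\times S)}
\le C_{J,S,\ell}\,R_J^{-m}\,m!
\end{equation}
for all $S\Subset\Omega$ and all integers $\ell,m\ge0$.
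\end{theorem}

Both assumptions are needed. In the scale of moduli of continuity, the
Lipschitz condition is the exact threshold.

\begin{theorem}\label{th:sharp}
\begin{enumerate}[\rm(a)]
\item Let $\omega:(0,1]\to(0,\infty)$ be nondecreasing, with
$\omega(r)/r\to\infty$ as $r\to0$. There is a bounded pseudoconvex complete
Reinhardt domain in $\mathbb C^2$, whose boundary is locally a graph with
modulus of continuity $O(\omega)$, on which \eqref{eq:main} fails for
$\ell=0$, for every nondegenerate interval $J$ and every neighborhood $S$ of
the origin, whatever the constants.
\item There are a bounded domain in $\mathbb C^2$ with $C^\infty$ boundary
and a compact subset $S$ for which \eqref{eq:main} fails for $\ell=0$ and
every interval $J$ having $0$ as an interior point.
\end{enumerate}
\end{theorem}

In particular, Theorem~\ref{th:main} is false for boundaries that are
H\"older continuous of every order less than one.

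Marinescu and Xing also ask which boundary control on a family of
degenerate weights makes the kernel inherit its Gevrey regularity. The
following classes give a sufficient condition.

\begin{definition}
Let $\B$ be the Banach space of Borel functions $\psi:\Omega\to\mathbb C$
that satisfy
\[
|\psi(z)|\le C\bigl(1+|\log\delta(z)|\bigr),\qquad
|\psi(z)-\psi(w)|\le C\Bigl(1+\Bigl|\log\frac{\delta(z)}{\delta(w)}\Bigr|\Bigr)
\]
for some $C$ and all $z,w\in\Omega$. The least such $C$ is $\|\psi\|_\B$.
Let $\W$ be the set of real $\varphi\in\B$ for which there are $a>-1$ and
$C$ with
\[
\varphi(z)-\varphi(w)\ge a\log\frac{\delta(w)}{\delta(z)}-C
\qquad\text{whenever }\delta(z)\le\delta(w).
\]
\end{definition}

The space $\B$ contains all bounded Borel functions, and
$\|\log\delta\|_\B\le1$. The set $\W$ is open among the real elements of
$\B$. It contains, for example, every $\varphi$ with
$e^{-\varphi}\asymp\delta^t(1+|\log\delta|)^\beta$, where $t>-1$ and
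$\beta\in\mathbb R$.

\begin{theorem}\label{th:general}
Let $\Omega$ be a bounded pseudoconvex domain with Lipschitz boundary.
\begin{enumerate}[\rm(a)]
\item For each $\varphi\in\W$ there is $\sigma>0$ such that, for every
$w\in\Omega$, the map $\psi\mapsto K_{\varphi+\psi}(\cdot,w)$ extends from
real $\psi$ to a holomorphic map
\[
\{\psi\in\B:\|\psi\|_\B<\sigma\}\longrightarrow
A^2(\Omega,\varphi+\sigma\log\delta).
\]
For $S\Subset\Omega$, these maps are bounded uniformly in $w\in S$, and
$K_{\varphi+\psi}$ stays bounded in each $C^\ell(S\times S)$.
\item Let $t\mapsto\varphi_t$ be a $C^\infty$ curve in $\B$ with values in
$\W$. Then $K_{\varphi_t}$ is smooth in $t$, and its derivatives are given
by \eqref{eq:formula} below. If $s\ge1$ and
$\|\partial_t^m\varphi_t\|_\B\le C_0^m(m!)^s$ for all $m\ge1$ on a compact
interval $J$, then
\[
\sup_{t\in J}\|\partial_t^mK_{\varphi_t}\|_{C^\ell(S\times S)}
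\le C_{S,\ell}\,C_1^m(m!)^s,\qquad m\ge0,
\]
with $C_1$ independent of $S$ and $\ell$.
\end{enumerate}
\end{theorem}

The proof depends on a regularity theorem for $\db$. Kohn \cite{Kohn73}
solved $\db$ in every Sobolev space $W^s$ on smoothly bounded pseudoconvex
domains. Harrington \cite{Harrington09} treated $C^k$ boundaries, in a range
of $s$ depending on $k$. For Lipschitz boundaries, small $s>0$ is covered by
\cite{BC00,Harrington08}, and the case $s=1$ is listed as open in
\cite[Problem~3]{Shaw25}.

\begin{theorem}\label{th:Kohn}
Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain with
Lipschitz boundary, and let $0\le p\le n$, $1\le q\le n$ and $s>0$. Every
$\db$-closed $v\in W^s_{p,q}(\Omega)$ can be written as $\db u$ with
$u\in W^s_{p,q-1}(\Omega)$ and $\|u\|_{W^s}\le C_s\|v\|_{W^s}$. If $v$ is
smooth on $\overline\Omega$, then $u$ can be chosen smooth on
$\overline\Omega$.
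\end{theorem}

The method is to place H\"ormander's solution operator between two
one-sided smoothing operators at each dyadic scale, and to sum over the
scales. The smoothing operators are a simple version of Rychkov's
cone-supported reproducing formula \cite{Rychkov99}, whose extension
operator was applied to $\db$ by Shi and Yao \cite{SY21}. Solving $\db$ at a
sequence of scales goes back to Dufresnoy \cite{Dufresnoy79}. The patching
errors are absorbed by Kohn's weight $e^{-T|z|^2}$ with $T$ large, as in
\cite{Kohn73,Chen14}. This yields one projection onto holomorphic functions
that is bounded on a prescribed range of the spaces $L^2_t$. From there we
follow the scheme of \cite[Section~4]{MX26}: conjugate by the weight, apply
the Kerzman--Stein identity, and recover the kernel from a radial test
function.

Section~2 collects preliminary facts. Section~3 proves
Theorem~\ref{th:Kohn} and constructs the projection. Section~4 proves
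Theorems~\ref{th:main} and~\ref{th:general}(a), and Section~5 proves
Theorem~\ref{th:general}(b). The examples of Theorem~\ref{th:sharp} are
given in Section~6.

\section{Preliminaries}

In Sections~2--5, $\Omega$ is bounded and pseudoconvex, and its boundary is
Lipschitz. Thus, near each boundary point and after a rigid motion of
$\mathbb R^{2n}$, it is the region above the graph of a Lipschitz function.
Put $d=\max\delta$ and
\[
E_k:=\{z\in\Omega:2^{-k-1}d<\delta(z)\le2^{-k}d\},\qquad k\ge0.
\]
We write $\one_k$ for multiplication by the characteristic function of
$E_k$.

\subsection{Lipschitz geometry}

\begin{lemma}\label{le:geometry}
There are finitely many real functions $\chi_j\in C_c^\infty(\mathbb C^n)$
with $\sum_j\chi_j^2=1$ on $\overline\Omega$, open balls
$U_j\Subset B(0,1)$, and constants $c,h_*\in(0,1)$ with the following
property. If $V_j:=\{z\in\Omega:\operatorname{dist}(z,\supp\chi_j)<4h_*\}$,
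then
\begin{equation}\label{eq:cone}
z+hy\in\Omega,\quad\delta(z+hy)\ge c\,(\delta(z)+h)
\qquad(z\in V_j,\ y\in\overline{U_j},\ 0<h\le h_*).
\end{equation}
Moreover, for $t>-1$,
\begin{equation}\label{eq:volume}
\int_{\Omega\cap B(\zeta,h)}\delta^t\,dV\le C_t\,h^{2n}(h+\delta(\zeta))^t
\qquad(\zeta\in\Omega,\ 0<h\le h_*).
\end{equation}
\end{lemma}

\begin{proof}
In a boundary chart $\{x_{2n}>g(x')\}$, the distance $\delta$ is comparable
to the height $x_{2n}-g(x')$. For $y$ in a small ball about
$(0,\ldots,0,1/2)$, translation by $hy$ increases the height by at least
$h/4$. Cover $\overline\Omega$ by finitely many charts and one interior
patch, on which \eqref{eq:cone} is trivial. Choose the $\chi_j$ subordinate
to this cover and take $h_*$ small. Estimate \eqref{eq:volume} is clear if
$\delta(\zeta)\ge2h$. Otherwise the ball lies in a chart, the height is
$O(h)$ on it, and we integrate in $x_{2n}$ first.
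\end{proof}

\subsection{Holomorphic operator families}

Let $H$ be a Hilbert space. A bounded map from a ball of a complex Banach
space into $H$ or $\mathcal L(H)$ is holomorphic, in the Fr\'echet sense, as
soon as its pairings with vectors from a dense subspace of $H$ are
holomorphic on each complex line; see \cite[Chapter~III]{Kato} and
\cite[Section~8]{Mujica}. We call this the weak criterion. If a holomorphic
family of operators is invertible at a point, its inverse is bounded and
holomorphic nearby, by the Neumann series.

\begin{lemma}[\cite{KS78}, {\cite[Lemma~2.1]{MX26}}]\label{le:KS}
If $A\in\mathcal L(H)$ is idempotent, then $D=A+A^*-\Id$ is invertible, and
$AD^{-1}$ is the orthogonal projection onto the range of $A$.
\end{lemma}

\begin{proof}
The operator $D$ is selfadjoint, and $D^2=\Id+(A-A^*)^*(A-A^*)\ge\Id$. The
orthogonal projection $P$ satisfies $PA=A$ and $PA^*=(AP)^*=P$. Hence
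$PD=A$.
\end{proof}

\subsection{The $L^2$ estimate}

For $b\ge0$ and $T\ge1$, let $X$ be the space of $(0,q)$-forms with
\[
\|u\|_X^2:=\int_\Omega|u|^2\delta^be^{-T|z|^2}\,dV<\infty.
\]
The degree $q$ is suppressed in the notation. Since $-\log\delta$ is
plurisubharmonic, H\"ormander's theorem
\cite[Theorem~2.2.1$'$]{Hormander65} shows that every $\db$-closed $v\in X$
of degree $q\ge1$ equals $\db u$ for some $u$ with
$\|u\|_X\le T^{-1/2}\|v\|_X$. Let $\Pi$ be the orthogonal projection of $X$
onto the closed forms. For $q\ge1$, let $Gv$ be the solution of
$\db u=\Pi v$ of least norm. Then
\begin{equation}\label{eq:Hormander}
\|G\|\le T^{-1/2},\qquad\db G=\Pi,\qquad
G\db u=u-\Pi u\quad\text{if }u,\db u\in X.
\end{equation}
The last identity holds in all degrees $q\ge0$.

\section{Sobolev estimates and bounded projections}

Fix $b\ge0$, real numbers $0<s_0\le s_1$, and an integer $N>s_1$. Let
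$T\ge1/h_*$ and put $h_k=2^{-k}/T$ for $k\ge0$. Until $T$ is fixed in
Proposition~\ref{pr:operators}, the constants $C$ \emph{do not depend on
$T$}, on $k$, or on $s\in[s_0,s_1]$.

\subsection{One-sided smoothing}

Let $X_1$ be the space of forms for which
\[
\|g\|_{X_1}:=\sum_{|\alpha|\le N}T^{-|\alpha|}\|\partial^\alpha g\|_X<\infty,
\]
where the derivatives act on the coefficients. Define
\[
e_k(u):=\inf_{g\in X_1}\bigl(\|u-g\|_X+2^{-kN}\|g\|_{X_1}\bigr),\qquad
\|u\|_{Y_s}^2:=\sum_{k\ge0}4^{ks}e_k(u)^2.
\]
The resulting Banach space $Y_s$ is the real interpolation space
$(X,X_1)_{s/N,2}$. We have $e_0(u)=\|u\|_X$ and $Y_s\subset Y_{s_0}\subset X$.
Let $Z_s$ be the closed subspace of $\db$-closed forms in $Y_s$.

The monomials are linearly independent on $U_j$, so we can choose
$\rho_j\in C_c^\infty(U_j)$ with $\int\rho_j=1$ and $\int y^\alpha\rho_j=0$
for $1\le|\alpha|<N$. For $z\in V_j$ and $k\ge0$, put
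\[
\Gamma_{j,k}u(z):=\int u(z+h_ky)\rho_j(y)\,dV(y),
\]
and set
\[
\Gamma_{j,-1}:=0,\qquad
\Phi_{j,k}:=\Gamma_{j,k}-\Gamma_{j,k-1},\qquad
\Psi_{j,k}:=\Gamma_{j,k}+\Gamma_{j,k-1}.
\]
By \eqref{eq:cone}, these averages use only values inside $\Omega$, and they
commute with $\db$ on $V_j$.

Let $\xi$ denote either multiplication by $\chi_j$ or exterior
multiplication by $\db\chi_j$. The forms $\Phi_{j,k}(\xi u)$ and
$\xi\Psi_{j,k}u$ vanish at distance greater than $h_*$ from $\supp\chi_j$.
We extend them by zero to all of $\Omega$.

\begin{lemma}\label{le:smoothing}
For $u\in X$ and $k\ge0$,
\begin{align}
\|\Phi_{j,k}(\xi u)\|_X&\le C\,e_k(u),\label{eq:Phi}\\
\|\xi\Psi_{j,k}u\|_X+2^{-kN}\|\xi\Psi_{j,k}u\|_{X_1}&\le C\|u\|_X.
\label{eq:Psi}
\end{align}
If $\|u_k\|_X+2^{-kN}\|u_k\|_{X_1}\le2^{-ks}a_k$ with $(a_k)\in\ell^2$, then
$\sum_ku_k$ converges in $X$, and
\begin{equation}\label{eq:synthesis}
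\Bigl\|\sum_ku_k\Bigr\|_{Y_s}\le C\|(a_k)\|_{\ell^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in V_j$, $y\in U_j$ and $0\le h\le1/T$. Then
$T\bigl||z+hy|^2-|z|^2\bigr|\le C$. Together with \eqref{eq:cone} and
$b\ge0$, this shows that the density $\delta^be^{-T|z|^2}$ at $z$ is at most
$C$ times its value at $z+hy$. Writing $X(V_j)$ for the norm taken over
$V_j$, we obtain
\begin{equation}\label{eq:translation}
\|u(\cdot+hy)\|_{X(V_j)}\le C\|u\|_X.
\end{equation}
Differentiating the kernel $\rho_j$ and using Minkowski's inequality gives
\[
T^{-|\alpha|}\|\partial^\alpha\Gamma_{j,k}u\|_{X(V_j)}
\le C\,2^{k|\alpha|}\|u\|_X,\qquad|\alpha|\le N.
\]
Since $\xi$ is bounded on $X$ and on $X_1$ uniformly in $T\ge1$, this proves
\eqref{eq:Psi}. It also gives $\|\Phi_{j,k}(\xi u)\|_X\le C\|u\|_X$, which
is \eqref{eq:Phi} for $k=0$.

For $g\in X_1$, apply Taylor's formula with integral remainder along the
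segments $[z,z+h_ky]\subset\Omega$. The moment conditions and
\eqref{eq:translation} yield
\[
\|\Gamma_{j,k}g-g\|_{X(V_j)}
\le Ch_k^N\sum_{|\alpha|=N}\|\partial^\alpha g\|_X\le C\,2^{-kN}\|g\|_{X_1}.
\]
Hence $\|\Phi_{j,k}(\xi g)\|_X\le C2^{-kN}\|g\|_{X_1}$ for $k\ge1$. Writing
$u=(u-g)+g$ proves \eqref{eq:Phi}.

Finally, $e_l(u_k)\le\min\{1,2^{(k-l)N}\}2^{-ks}a_k$. Therefore
\[
2^{ls}e_l\Bigl(\sum_ku_k\Bigr)
\le\sum_{k\ge l}2^{-(k-l)s}a_k+\sum_{k<l}2^{-(l-k)(N-s)}a_k,
\]
and Young's inequality gives \eqref{eq:synthesis}.
\end{proof}

\subsection{Solution operators and projections}

For a bounded operator $A$ on $X$, possibly changing the degree, define
\begin{align*}
\T(A)u&:=\sum_{j}\sum_{k\ge0}\chi_j\,\Psi_{j,k}A\,\Phi_{j,k}(\chi_ju),\\
\T'(A)u&:=\sum_{j}\sum_{k\ge0}\db\chi_j\wedge\Psi_{j,k}A\,\Phi_{j,k}(\chi_ju),\\
\T''(A)u&:=\sum_{j}\sum_{k\ge0}\chi_j\,\Psi_{j,k}A\,\Phi_{j,k}(\db\chi_j\wedge u).
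\end{align*}
Apply Lemma~\ref{le:smoothing} with $a_k=C\|A\|\,2^{ks}e_k(u)$. For
$u\in Y_s$ the three series converge in $X$, and
\begin{equation}\label{eq:transfer}
\|\T(A)u\|_{Y_s}+\|\T'(A)u\|_{Y_s}+\|\T''(A)u\|_{Y_s}
\le C\|A\|\,\|u\|_{Y_s}.
\end{equation}

For fixed $j$ the averages are convolutions, so they commute at points of
$\Omega\cap\supp\chi_j$. There we have
$\Psi_{j,k}\Phi_{j,k}=\Gamma_{j,k}^2-\Gamma_{j,k-1}^2$. The sum over $k$
telescopes, and $\chi_j\Gamma_{j,k}^2(\chi_ju)\to\chi_j^2u$ in
$L^2_{\rm loc}(\Omega)$. Thus
\begin{equation}\label{eq:reproducing}
\T(\Id)=\Id.
\end{equation}

\begin{proposition}\label{pr:operators}
If $T$ is large enough, there are linear maps
$\mathcal S:Z_{s_0}\to Y_{s_0}$ in degrees $q\ge1$, and
$Q:Y_{s_0}\to Z_{s_0}$ in degrees $q\ge0$, such that
\[
\db\mathcal Sv=v,\qquad Qv=v\qquad(v\in Z_{s_0}).
\]
For every $s\in[s_0,s_1]$ they restrict to bounded maps
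$\mathcal S:Z_s\to Y_s$ and $Q:Y_s\to Z_s$.
\end{proposition}

\begin{proof}
Differentiate term by term in the sense of distributions. Since $\db\Pi=0$
and $\db G=\Pi$, we get, for $u\in Y_s$,
\begin{equation}\label{eq:dbarT}
\db\,\T(\Pi)u=\T'(\Pi)u,\qquad
\db\,\T(G)u=\T'(G)u+\T(\Pi)u,
\end{equation}
the second identity being for $q\ge1$. If $v\in Z_s$, then
$\db\,\Phi_{j,k}(\chi_jv)=\Phi_{j,k}(\db\chi_j\wedge v)\in X$. Hence
\eqref{eq:Hormander} and \eqref{eq:reproducing} give
\begin{equation}\label{eq:closed}
\T(\Pi)v=v-\T''(G)v.
\end{equation}

For $v\in Z_s$ of degree $q\ge1$, it follows that
\[
\db\,\T(G)v=v+\mathcal Ev,\qquad\mathcal E:=\T'(G)-\T''(G).
\]
This identity shows that $\mathcal Ev$ is closed. By \eqref{eq:transfer},
$\mathcal E$ therefore maps $Z_s$ to itself with norm at most $CT^{-1/2}$.
For large $T$ we may put
\[
\mathcal S:=\T(G)(\Id+\mathcal E)^{-1}.
\]
Then $\db\mathcal S=\Id$, and $\mathcal S:Z_s\to Y_s$ has norm at most
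$CT^{-1/2}$.

By \eqref{eq:dbarT}, the form $\T'(\Pi)u$ is closed, and
\[
Q_1:=\T(\Pi)-\mathcal S\,\T'(\Pi)
\]
maps $Y_s$ boundedly into $Z_s$. (The second term is zero if $q=n$.) By
\eqref{eq:closed}, on $Z_s$ we have
\[
Q_1-\Id=-\T''(G)-\mathcal S\,\T'(\Pi),
\]
whose norm is at most $CT^{-1/2}$. For large $T$, put
$Q:=(Q_1|_{Z_s})^{-1}Q_1$. Both inverses are Neumann series that converge
for all $s\in[s_0,s_1]$. Hence $\mathcal S$ and $Q$ do not depend on $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Kohn}]
We may assume $p=0$. Take $b=0$ and fix $T$. Then $X=L^2(\Omega)$ and
$X_1=W^N(\Omega)$, with equivalent norms. Stein's extension operator
\cite[Chapter~VI]{Stein70} is bounded on both spaces, and
$(L^2,W^N)_{s/N,2}=W^s$ on $\mathbb R^{2n}$ \cite[Chapter~6]{BL76}. Hence
$Y_s=W^s(\Omega)$, and $u=\mathcal Sv$ proves the first assertion.

For the second we use the usual Mittag-Leffler argument. Let $k\ge1$, and
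take $Q$ for the interval $[k,k+1]$. Approximating a closed form in $W^k$ by
forms smooth on $\overline\Omega$ and applying $Q$ shows that the closed
forms in $W^{k+1}$ are dense among those in $W^k$. We can therefore choose
solutions $u_k\in W^k$ of $\db u_k=v$ inductively, so that
$\|u_{k+1}-u_k\|_{W^k}\le2^{-k}$. Their limit is a solution that belongs to
every $W^k(\Omega)$, and so it is smooth on $\overline\Omega$.
\end{proof}

\subsection{A projection on the spaces $L^2_t$}

\begin{proposition}\label{pr:projection}
Let $-1<t_-<t_+$. There is a bounded projection $\Q$ of $L^2_{t_+}$ onto
$A^2_{t_+}$ that is bounded on $L^2_t$ for every $t\in[t_-,t_+]$.
\end{proposition}

\begin{proof}
Take $b=t_++2$, $s_0=1$ and $s_1=(b-t_-)/2$. Fix $T$ and $Q$ as in
Proposition~\ref{pr:operators}, in degree zero. Constants may now depend on
$T$ and $t$, and $\|\cdot\|_X\asymp\|\cdot\|_b$. For $t\in[t_-,t_+]$, put
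$s=(b-t)/2\in[s_0,s_1]$.

Step 1. {\it A map from $L^2_t$ to $Y_s$}. Take a smooth Whitney partition
of unity $(\theta_k)$ on $\Omega$ with
$\supp\theta_k\subset\bigcup_{|l-k|\le1}E_l$ and
$|\partial^\alpha\theta_k|\le C_\alpha2^{k|\alpha|}$. Let $\kappa_k$ be a
fixed radial mollifier, rescaled to have support in $B(0,2^{-k-3}d)$. Put
\[
\mathcal Mf:=\sum_{k\ge0}\theta_k\,(f*\kappa_k).
\]
By the mean value property, $\mathcal Mf=f$ for holomorphic $f$. The $k$th
term involves $f$ only on $\bigcup_{|l-k|\le2}E_l$, so
\[
\|\partial^\alpha(\theta_k(f*\kappa_k))\|_b
\le C\,2^{k|\alpha|}2^{-ks}\sum_{|l-k|\le2}\|\one_lf\|_t,\qquad|\alpha|\le N.
\]
By \eqref{eq:synthesis}, $\mathcal M:L^2_t\to Y_s$ is bounded.

Step 2. {\it The inclusion $Y_s\subset L^2_t$}. By \eqref{eq:cone} and the
Cauchy--Schwarz inequality,
\[
|\Gamma_{j,k}f(z)|^2\le Ch_k^{-2n}
\int_{B(z,h_k)\cap\{\delta\ge ch_k\}}|f|^2\,dV,\qquad z\in V_j.
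\]
For $-1<t'\le b$, Fubini's theorem and \eqref{eq:volume} then give
\[
\int_{V_j}|\Gamma_{j,k}f|^2\delta^{t'}dV
\le C\int_{\{\delta\ge ch_k\}}|f|^2\delta^{t'}dV
\le C\,2^{k(b-t')}\|f\|_b^2.
\]
Let $u\in Y_s$. By \eqref{eq:reproducing}, $u=\sum_ku_k$ with
$u_k=\sum_j\chi_j\Psi_{j,k}\Phi_{j,k}(\chi_ju)$. The last estimate and
\eqref{eq:Phi} show that $\|u_k\|_{t'}\le C2^{k(b-t')/2}e_k(u)$. Hence
\[
\|\one_lu_k\|_t\le C\,2^{(k-l)(t-t')/2}\,2^{ks}e_k(u).
\]
Fix $0<\eta<\min\{1,t+1\}$. Taking $t'=t+\eta$ for $k\ge l$, and $t'=t-\eta$
for $k<l$, we obtain
\[
\|\one_lu\|_t\le C\sum_k2^{-\eta|k-l|/2}\,2^{ks}e_k(u).
\]
Young's inequality gives $\|u\|_t\le C\|u\|_{Y_s}$.

The operator $\Q:=Q\mathcal M$ is thus bounded on each $L^2_t$, and its
values are holomorphic. If $f\in A^2_{t_+}$, then
$f=\mathcal Mf\in Z_{s_0}$, so $\Q f=f$.
\end{proof}

\section{Real analyticity}

Fix $\varphi\in\W$. There are $-1<a\le a'$ such that
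\begin{equation}\label{eq:slopes}
a\log\frac{\delta(w)}{\delta(z)}-C\le\varphi(z)-\varphi(w)
\le a'\log\frac{\delta(w)}{\delta(z)}+C
\qquad\text{for }\delta(z)\le\delta(w).
\end{equation}
Choose $\eta>0$ with $a-2\eta>-1$. Let $\Q$ be the projection of
Proposition~\ref{pr:projection} for $t_-=a-2\eta$ and $t_+=a'+2\eta$. We
write $H=L^2(\Omega,dV)$ and $\lambda=\log\delta$. Note that
\begin{equation}\label{eq:exp}
|e^{\pm\psi}|\le C_\gamma\,\delta^{-\gamma}
\qquad\text{if }\|\psi\|_\B\le\gamma.
\end{equation}

\subsection{The conjugated projection}

For $\psi\in\B$ and compactly supported $f\in H$, put
\begin{equation}\label{eq:A}
A(\psi)f:=e^{-(\varphi+\psi)/2}\,\Q\bigl(e^{(\varphi+\psi)/2}f\bigr).
\end{equation}

\begin{lemma}\label{le:conjugation}
Formula \eqref{eq:A} defines a bounded holomorphic map from the ball
$\{\|\psi\|_\B<\eta\}$ into $\mathcal L(H)$. For real $\psi$ in this ball,
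$A(\psi)$ is an idempotent with range
$e^{-(\varphi+\psi)/2}A^2(\Omega,\varphi+\psi)$.
\end{lemma}

\begin{proof}
Since $\delta\asymp2^{-k}$ on $E_k$, the bounds for $\Q$ on $L^2_{t_\pm}$
give
\[
\|\one_k\Q\one_l\|_{\mathcal L(H)}\le C\,2^{(k-l)t_\pm/2}.
\]
Let $z\in E_k$ and $w\in E_l$. By \eqref{eq:slopes},
$e^{(\varphi(w)-\varphi(z))/2}$ is at most $C2^{-(k-l)a/2}$ if $k\ge l$, and
at most $C2^{(l-k)a'/2}$ if $k<l$. Moreover,
$|e^{(\psi(w)-\psi(z))/2}|\le C2^{\eta|k-l|/2}$. Using $t_-$ in the first
case and $t_+$ in the second, we find
\[
\|\one_kA(\psi)\one_l\|_{\mathcal L(H)}\le C\,2^{-\eta|k-l|/2}.
\]
By Young's inequality, $A(\psi)$ extends to $H$ with uniformly bounded norm.
Elements of $\B$ are bounded on compact sets. Hence, for compactly supported
$f$ and $g$, the function $\langle A(\psi)f,g\rangle_H$ is holomorphic on
complex lines, and the weak criterion applies.

Let $\psi$ be real. By \eqref{eq:slopes} and \eqref{eq:exp},
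$e^{-\varphi-\psi}\ge c\,\delta^{t_+}$. Thus $L^2(\Omega,\varphi+\psi)$
embeds continuously in $L^2_{t_+}$, and \eqref{eq:A} remains valid for all
$f\in H$. The last assertion follows because $\Q$ has holomorphic values and
fixes $A^2_{t_+}$.
\end{proof}

\subsection{The orthogonal projection}

Put
\[
D(\psi_1,\psi_2):=A(\psi_1)+A(\overline{\psi_2})^*-\Id,\qquad
F(\psi_1,\psi_2):=A(\psi_1)D(\psi_1,\psi_2)^{-1}.
\]
The family $D$ is holomorphic in $(\psi_1,\psi_2)$, and $D(0,0)$ is
invertible by Lemma~\ref{le:KS}. Hence there is $\sigma\in(0,\eta/4)$ such
that $F$ is bounded and holomorphic for
$\|\psi_1\|_\B,\|\psi_2\|_\B<4\sigma$. The same lemma shows that
\begin{equation}\label{eq:F}
F(\psi,\psi)=e^{-(\varphi+\psi)/2}P_{\varphi+\psi}\,e^{(\varphi+\psi)/2}
\qquad\text{for real }\psi.
\end{equation}

Let $\|\psi\|_\B<\sigma$ and $0\le\gamma\le2\sigma$. Multiplication by
$\delta^{\gamma/2}$ is bounded on $H$, and \eqref{eq:A} gives
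\[
A(\psi)\delta^{\gamma/2}=\delta^{\gamma/2}A(\psi+\gamma\lambda),\qquad
\delta^{\gamma/2}A(\overline\psi)=A(\overline\psi-\gamma\lambda)\delta^{\gamma/2}.
\]
Adding the first identity to the adjoint of the second, we get
$D(\psi,\psi)\delta^{\gamma/2}
=\delta^{\gamma/2}D(\psi+\gamma\lambda,\psi-\gamma\lambda)$. Therefore
\begin{equation}\label{eq:intertwine}
F(\psi,\psi)\,\delta^{\gamma/2}
=\delta^{\gamma/2}F(\psi+\gamma\lambda,\psi-\gamma\lambda).
\end{equation}
In particular, taking $\psi=0$,
\begin{equation}\label{eq:openness}
P_\varphi\text{ is bounded on }L^2(\Omega,\varphi+\gamma\lambda)
\text{ for }0\le\gamma\le2\sigma.
\end{equation}

\subsection{The kernel}

\begin{proof}[Proof of Theorem~\ref{th:general}(a)]
Given $S\Subset\Omega$, choose a radial $f\in C_c^\infty(\mathbb C^n)$ with
integral one, supported in the ball about $0$ of radius
$\operatorname{dist}(S,\partial\Omega)/2$. Put $f_w=f(\cdot-w)$ for $w$ near
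$S$. For real $\psi$, the mean value property gives
\[
K_{\varphi+\psi}(\cdot,w)=P_{\varphi+\psi}(e^{\varphi+\psi}f_w).
\]
By \eqref{eq:F} and \eqref{eq:intertwine} with $\gamma=2\sigma$, this reads
\begin{equation}\label{eq:kernel}
K_{\varphi+\psi}(\cdot,w)=e^{(\varphi+\psi)/2}\delta^{\sigma}\,
F(\psi+2\sigma\lambda,\psi-2\sigma\lambda)
\bigl(\delta^{-\sigma}e^{(\varphi+\psi)/2}f_w\bigr).
\end{equation}
We take \eqref{eq:kernel} as the definition for complex $\psi$ with
$\|\psi\|_\B<\sigma$.

The vector to which $F$ is applied has compact support. It is bounded in
$H$, uniformly for $w$ near $S$, and holomorphic in $\psi$. By
\eqref{eq:exp}, $|e^{\psi/2}|\delta^{\sigma/2}\le C$. Hence the left factor
in \eqref{eq:kernel} maps $H$ into $L^2(\Omega,\varphi+\sigma\lambda)$ with
uniformly bounded norm. Testing against compactly supported functions, the
weak criterion shows that \eqref{eq:kernel} is a bounded holomorphic map
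into this space.

Write $\psi=\psi_1+i\psi_2$ with $\psi_1,\psi_2$ real. The set of
$\zeta\in\mathbb C$ with $\|\psi_1+\zeta\psi_2\|_\B<\sigma$ is open and
convex, and it contains $0$ and $i$. By the identity theorem in $\zeta$,
every continuous linear relation that holds for real $\psi$ holds for all
$\psi$. Thus \eqref{eq:kernel} is independent of $f$, and it takes values in
the closed subspace $A^2(\Omega,\varphi+\sigma\lambda)$.

A derivative in $w$ only replaces $f_w$ by a derivative of $f_w$, so it
satisfies the same bounds. Derivatives in $z$ are controlled by Cauchy's
estimates. Consequently every spatial derivative of $K_{\varphi+\psi}(z,w)$
is holomorphic in $\psi$ and bounded uniformly on $S\times S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $t_0>-1$, apply Theorem~\ref{th:general}(a) with $\varphi=-t_0\lambda$
and $\psi=-(\tau-t_0)\lambda$. This extends $K_t$ holomorphically to the
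disc $|\tau-t_0|<\sigma$, with a bound in each $C^\ell(S\times S)$. Here
$\sigma$ depends only on $\Omega$ and $t_0$. Cauchy's inequalities give
\eqref{eq:main} for $|t-t_0|\le\sigma/2$, with radius $\sigma/2$. Finitely
many such intervals cover $J$.
\end{proof}

\section{Derivative formulas and Gevrey regularity}

Let $(\varphi_t)$ be as in Theorem~\ref{th:general}(b), and write
$K^{(m)}=\partial_t^mK_{\varphi_t}(\cdot,w)$. These derivatives exist by
part~(a). Following \cite{MX26}, let $\Lambda_m$ be the set of tuples
$\alpha=(\alpha_1,\ldots,\alpha_r)$ of positive integers with sum $m$, let
$\alpha!=\prod_j\alpha_j!$, and put
\[
B_k:=e^{\varphi_t}\partial_t^ke^{-\varphi_t},\qquad
P_{t,k}f:=-P_{\varphi_t}(B_kf),\qquad
P_{t,\alpha}:=P_{t,\alpha_r}\circ\cdots\circ P_{t,\alpha_1}.
\]
The formula to be proved is
\begin{equation}\label{eq:formula}
K^{(m)}=\sum_{\alpha\in\Lambda_m}\frac{m!}{\alpha!}\,
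P_{t,\alpha}\bigl(K_{\varphi_t}(\cdot,w)\bigr),\qquad m\ge1.
\end{equation}
It was obtained in \cite{MX26} for weights smooth up to the boundary, and
for $\varphi_t=-t\log\delta$ on $C^2$ pseudoconvex domains.

\begin{proof}[Proof of Theorem~\ref{th:general}(b)]
Fix $t$, put $\varphi=\varphi_t$, and take $\sigma$ as in Section~4. We have
$|B_k|\le C_k(1+|\lambda|)^k$. By \eqref{eq:openness}, $P_{t,k}$ therefore
maps $L^2(\Omega,\varphi+\gamma\lambda)$ into
$A^2(\Omega,\varphi+\gamma'\lambda)$ whenever
$0\le\gamma'<\gamma\le\sigma$. So each term in \eqref{eq:formula} is well
defined.

By part~(a), \eqref{eq:exp} and the weak criterion, the map
$\psi\mapsto e^{-\psi}K_{\varphi+\psi}(\cdot,w)$ is holomorphic from
$\{\|\psi\|_\B<\sigma/2\}$ into $L^2(\Omega,\varphi)$. For real $\psi$ in
this ball, $K_\varphi(\cdot,z)$ belongs to $A^2(\Omega,\varphi+\psi)$. The
reproducing property then gives
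\[
P_\varphi\bigl(e^{-\psi}K_{\varphi+\psi}(\cdot,w)\bigr)(z)
=\int_\Omega K_{\varphi+\psi}(\cdot,w)\overline{K_\varphi(\cdot,z)}\,
e^{-\varphi-\psi}dV=K_\varphi(z,w).
\]
Put $\psi=\varphi_{t+u}-\varphi_t$ and differentiate $m$ times at $u=0$. The
derivative of the argument of $P_\varphi$ exists in $L^2(\Omega,\varphi)$,
and Leibniz's rule identifies it on compact sets. Since
$P_\varphi K^{(m)}=K^{(m)}$, we obtain
\[
\frac{K^{(m)}}{m!}=\sum_{k=1}^m\frac1{k!}\,
P_{t,k}\Bigl(\frac{K^{(m-k)}}{(m-k)!}\Bigr).
\]
Induction on $m$ gives \eqref{eq:formula}, with $k$ as the last entry of
$\alpha$.

Now assume the Gevrey bound on $J$. By compactness there is $R>0$ such that
the extensions in part~(a) exist on the balls of radius $R$ about all
$\varphi_t$, $t\in J$, with bounds in $C^\ell(S\times S)$ independent of
$t$. For $m\ge1$, let
$\pi_m(u)=\sum_{k=1}^m(\partial_t^k\varphi_t)\,u^k/k!$. By the chain rule,
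$\partial_t^mK_{\varphi_t}$ is the $m$th derivative of
$K_{\varphi_t+\pi_m(u)}$ at $u=0$. Since $k!\le m^k$ for $k\le m$,
\[
\|\pi_m(u)\|_\B\le\sum_{k\ge1}\bigl(C_0m^{s-1}|u|\bigr)^k<R
\qquad\text{for complex }u\text{ with }|u|\le c\,m^{1-s},
\]
where $c$ depends only on $C_0$ and $R$. Cauchy's inequality and
$m^m\le e^mm!$ yield
\[
\|\partial_t^mK_{\varphi_t}\|_{C^\ell(S\times S)}
\le C_{S,\ell}\,m!\,c^{-m}m^{(s-1)m}
\le C_{S,\ell}\,(e^{s-1}/c)^m(m!)^s.\qedhere
\]
\end{proof}

\section{Counterexamples}

In this section $(z,w)$ denotes a point of $\mathbb C^2$.

\subsection{Boundaries that are not Lipschitz}

We construct a domain on which the squared norms of the monomials, as
functions of the complex exponent, have zeros accumulating at every point of
$(-1,\infty)$. The zeros are detected by the argument of Yang and Lee
\cite{YL52}.

\begin{proof}[Proof of Theorem~\ref{th:sharp}(a)]
Step 1. {\it The domain}. Let $(t_j)_{j\ge1}$ be a sequence in
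$(-1,\infty)$ in which each rational number greater than $-1$ occurs
infinitely often. For integers $p_j$ to be chosen, put $r_0=1$ and
\[
\nu_j=2p_j+1,\qquad\eps_j=\frac{2+t_j}{\nu_j},\qquad
r_j=e^{-j}\eps_j,\qquad v_j(u)=\eps_j\log^+\frac u{r_j}.
\]
The function $v_j$ has Lipschitz constant $e^j$ for every choice of $p_j$,
and $v_j(1)\to0$ as $p_j\to\infty$. Since $\omega(r)/r\to\infty$, we can
choose the $p_j$ inductively so large that
\[
\eps_j\le v_j(1)\le r_{j-1}/8,\qquad
|v_j(u)-v_j(u')|\le2^{-j}\omega(|u-u'|)\quad(0\le u<u'\le1).
\]
Then $\sum_{i>j}v_i\le r_j/4$ on $[0,1]$ for every $j\ge0$. Put
\[
v=\sum_{j\ge1}v_j,\qquad h(u)=(1-u)e^{-v(u)},\qquad
\Omega=\{|z|<1,\ |w|<h(|z|)\}.
\]
This is a complete Reinhardt domain. It is pseudoconvex because
$-\log h(|z|)$ is subharmonic.

The function $h$ has modulus of continuity $O(\omega)$. Its inverse is
Lipschitz, since $h'\le-e^{-1/4}$ almost everywhere. After a rotation,
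$\partial\Omega$ is given near a point with $w\ne0$ by
$\operatorname{Re}w=(h(|z|)^2-(\operatorname{Im}w)^2)^{1/2}$. Near a point
with $w=0$ it is given by
$\operatorname{Re}z=(h^{-1}(|w|)^2-(\operatorname{Im}z)^2)^{1/2}$. So the
boundary has the required regularity.

Step 2. {\it The moments}. Put $M_p(\tau)=\int_\Omega|w|^{2p}\delta^\tau dV$
and $\nu=2p+1$. Let $x$ be the radius of the largest bidisc in $\Omega$ with
center $(z,w)$ and equal radii. Then $x\le\delta\le\sqrt2\,x$, and
\[
(|z|,|w|)=(u-x,\,h(u)-x),\qquad0<u<1,\quad0<x\le\min\{u,h(u)\},
\]
for a unique $u$. This change of variables has Jacobian $1+|h'(u)|$. Hence,
for $t$ in a compact subset of $(-1,\infty)$,
\begin{equation}\label{eq:moment}
M_p(t)\asymp\int_0^1(1+|h'(u)|)\int_0^{\min\{u,h(u)\}}
(u-x)(h(u)-x)^\nu x^t\,dx\,du.
\end{equation}
Let $g(u)=u+v(u)$. Then $1+|h'|\le2g'$ and
$(h-x)^\nu\le e^{-\nu g}e^{-\nu x}$, so
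\begin{equation}\label{eq:upper}
M_p(t)\le C\int_0^1I(u)\,du,\qquad
I(u):=u\min\{u,1/\nu\}^{1+t}e^{-\nu g(u)}g'(u).
\end{equation}
In particular, $M_p$ is holomorphic for $\operatorname{Re}\tau>-1$.

Fix a rational $t_*>-1$ and consider the indices $j$ with $t_j=t_*$. Write
$p,\nu,\eps,r$ for $p_j,\nu_j,\eps_j,r_j$, and put
$\beta=\nu\eps=2+t_*$. The constants below are independent of $j$. For
$r<u<\eps$ we have $v_i(u)=0$ when $i<j$, and therefore
\[
g(u)=\eps\log(u/r)+O(\eps),\qquad
e^{-\nu g(u)}\asymp(u/r)^{-\beta},\qquad
1+|h'(u)|\asymp g'(u)\asymp\eps/u.
\]
For such $u$ we also have $u\le1/8$ and $h(u)\ge1/2$. If $x\le u/2$, it
follows that
\[
(h-x)^\nu\ge(1-u)^{2\nu}e^{-\nu v}\ge c\,(u/r)^{-\beta}.
\]
So the contribution of $r<u<\eps$, both to \eqref{eq:moment} and to
\eqref{eq:upper}, is comparable to
\[
\int_r^\eps u^{2+t}(u/r)^{-\beta}\,\frac\eps u\,du
=\eps r^{2+t}\int_0^je^{(t-t_*)y}\,dy.
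\]
The remaining parts of \eqref{eq:upper} satisfy
\begin{align*}
\int_0^rI\,du&\le r^{2+t}g(r)\le C\eps r^{2+t},\\
\int_\eps^1I\,du&\le\nu^{-1-t}\int_{g(\eps)}^\infty ye^{-\nu y}\,dy
\le Cj\,\eps^{3+t}e^{-\beta j}=Cj\,\eps r^{2+t}e^{j(t-t_*)}.
\end{align*}
Here we used $u\le g(u)$ and $g(\eps)=j\eps+O(\eps)$. Thus the holomorphic
functions $G_j(\tau):=M_{p_j}(\tau)/(\eps_jr_j^{2+\tau})$ satisfy
\begin{equation}\label{eq:corner}
c\,e^{j(t-t_*)_+}\le G_j(t)\le Cj\,e^{j(t-t_*)_+},
\end{equation}
locally uniformly for $t>-1$.

Step 3. {\it Zeros}. Let $\Delta\Subset\{\operatorname{Re}\tau>-1\}$ be a
disc centered at $t_*$. Suppose that none of these $G_j$ vanishes in
$\Delta$. Take the branches of $j^{-1}\log G_j$ that are real on the real
diameter. Since $|G_j(\tau)|\le G_j(\operatorname{Re}\tau)$, their real
parts are uniformly bounded above by \eqref{eq:corner}, and their values at
$t_*$ are bounded. A subsequence therefore converges to a holomorphic
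function on $\Delta$. By \eqref{eq:corner}, the limit equals $(t-t_*)_+$ on
the real diameter, which is impossible. Hence every disc about $t_*$
contains a zero of some $M_p$.

The monomials form an orthogonal basis of $A^2_t$, so
\[
K_t\bigl((0,w),(0,w')\bigr)=\sum_{p\ge0}\frac{(w\overline{w'})^p}{M_p(t)}.
\]
Suppose that \eqref{eq:main} holds for a nondegenerate interval $J$ and a
neighborhood $S$ of the origin. Choose a rational $t_*$ inside $J$. Cauchy's
formula in $w$ shows that $|\partial_t^m(1/M_p)|\le C_pR_J^{-m}m!$ on $J$.
Thus each $1/M_p$ continues holomorphically to the disc $|\tau-t_*|<R_J$. By
the identity theorem, no $M_p$ vanishes in the part of this disc where
$\operatorname{Re}\tau>-1$. This is a contradiction.
\end{proof}

\begin{remark}
The radius $R_J$ has no lower bound independent of the domain, even for
smooth strictly pseudoconvex domains and $J\subset(0,\infty)$ nondegenerate.
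Indeed, exhaust the domain above by regular sublevel sets of a smooth,
rotation invariant, strictly plurisubharmonic exhaustion function. These
sets are complete Reinhardt domains. Their moments converge to $M_p$ locally
uniformly on $\operatorname{Re}\tau>0$, by dominated convergence. By
Hurwitz's theorem, these moments have zeros arbitrarily close to any given
$t_*>0$, and the last paragraph of the proof applies.
\end{remark}

\subsection{Domains that are not pseudoconvex}

The next example is modeled on Barrett's Hartogs domains \cite{Barrett84}.

\begin{proof}[Proof of Theorem~\ref{th:sharp}(b)]
Let $\vartheta\ge0$ be a smooth convex function on $\mathbb R$ that vanishes
on $[2,10]$ and exceeds $16$ outside $(1,11)$. Put
\[
\rho(z,w)=\bigl(|z-e^{i|w|}|-5\bigr)^2+\vartheta(|w|)-16,\qquad
\Omega=\{\rho<0\}.
\]
The slices of $\Omega$ for fixed $w$ are annuli, and $\Omega$ is a bounded
domain. The function $\rho$ is smooth near $\overline\Omega$. At a zero of
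$\rho$, either $\partial\rho/\partial z\ne0$, or $\vartheta=16$ and
$\vartheta'\ne0$. So the boundary is smooth.

Since $\rho(0,w)\ge0$, we have $\delta\le|z|$ on $\Omega$. Hence
$1/z\in A^2_t$ for all $t>0$. Let $S=\{|z|=5,\ |w|=6\}\subset\Omega$, and
let $\Res f$ be the mean value of $zf$ over this torus. Then $\Res(1/z)=1$.

We claim that $\Res$ vanishes on $A^2_0$. Let $f\in A^2_0$, and let
$f_0\in A^2_0$ be its average over the rotations of $w$. Being holomorphic
and rotation invariant, $f_0$ is locally independent of $w$. It thus equals
a holomorphic function $f_1(z)$ on
$\{2<|z|<8,\ 2<|w|<10\}\subset\Omega$. For $2<r<10$, the function
$f_0(\cdot,r)$ continues $f_1$ to
\[
D_r=\{|z|<8,\ |z-e^{ir}|>1\}.
\]
Each $D_r\cap D_{r'}$ is connected, because the two removed discs both
contain $0$. The continuations therefore agree on overlaps. A point with
$0<|z|<8$ lies in $D_r$ whenever $\operatorname{Re}(ze^{-ir})<0$, and this
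holds for a set of $r\in(2,10)$ of measure at least $\pi$. Consequently
$f_1$ is holomorphic on $\{0<|z|<8\}$, and it is square integrable there by
Fubini's theorem. Its singularity at $0$ is removable, so $\Res f=0$.

The squared norm of $\Res$ on $A^2_t$ is thus zero for $-1<t\le0$ and
positive for $t>0$. On the other hand, it is the integral of $K_t$ against a
fixed finite measure on $S\times S$. If \eqref{eq:main} held near $t=0$, it
would be real analytic there, which is impossible.
\end{proof}

\end{document}
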